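\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A (McDuff, Liu, Ohta--Ono)}
\newtheorem*{thmB}{Theorem B (Taubes, Fintushel--Stern)}
\newtheorem*{thmC}{Theorem C (Rivi\`ere, M\"uller--Schikorra)}
\newtheorem*{thmD}{Theorem D (Heinz)}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tx}{\tilde X}
\newcommand{\tl}{\tilde L}
\newcommand{\F}{\mathcal F}

\begin{document}

\title{On the Asphericity of Foliated Symplectic $4$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Symplectic, aspherical, taut foliation, Novikov's theorem}

\begin{abstract}
D. Kotschick conjectured that a closed four-manifold which is symplectic for both orientations is ruled or aspherical. The standard examples, among them all symplectic products $M^3\times S^1$, carry a foliation by surfaces which preserves a transverse area form and is taut. We prove the conjecture for every manifold with such a foliation. Equivalently, we prove it whenever the two symplectic forms can be chosen so that their difference has square zero. If the manifold is not ruled, we also show that every leaf is $\pi_1$-injective and that the Euler class of the foliation satisfies Thurston's inequality on all singular surfaces. Thus the theorems of Novikov and Thurston on taut foliations of three-manifolds hold for these foliations in dimension four.
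\end{abstract}

\maketitle

\section{Introduction}

D. Kotschick conjectured that a closed $4$-manifold carrying symplectic forms for both of its orientations is either ruled (an $S^2$-bundle over a surface) or aspherical; see \cite{ko} and the introduction of \cite{mc}. McCarthy \cite{mc} proved this for products $M^3\times S^1$, subject to the geometrization of $3$-manifolds. Friedl and Vidussi \cite{fv} later answered Taubes' question by showing that such a product is symplectic only if $M$ fibers over the circle. Further restrictions on manifolds which are symplectic for both orientations appear in \cite{ko,dr}, and symplectic small covers were recently shown to be aspherical \cite{ch}. The main tool in these results is Seiberg--Witten theory. It excludes essential \emph{embedded} spheres, whereas asphericity concerns all maps of spheres.

The standard examples have a common origin. Let $X$ be a closed $4$-manifold with $2$-forms $\nu$ and $\eta$ such that
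\begin{equation}\label{eq:hyp}
d\nu=d\eta=0,\qquad \nu\wedge\nu=0,\qquad \nu\wedge\eta\ \text{ is nowhere zero.}
\end{equation}
For large $K$, the forms $\eta+K\nu$ and $\eta-K\nu$ are symplectic and induce opposite orientations. The kernel of $\nu$ is tangent to a foliation $\F$ by surfaces, and $\nu$ is a transverse area form invariant under holonomy. The closed form $\eta$ is an area form on every leaf. We use $\eta$ to orient the leaves, and we call an oriented foliation \emph{taut} if some closed form is positive on its leaves. So \eqref{eq:hyp} describes exactly the taut foliations with an invariant transverse area form.

By Thurston's construction \cite{t1}, such forms exist on every oriented surface bundle over a surface whose fiber is nonzero in real homology. In particular they exist on every symplectic $M^3\times S^1$. The symplectic pairs of Bande and Kotschick \cite{bk}, which include those on irreducible quotients of the bidisc, are the special case in which $\eta\wedge\eta=0$ as well. In general there is neither a fibration nor a second foliation, and $\F$ need not have a compact leaf.

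Write $e\in H^2(X;\mathbb Z)$ for the Euler class of $T\F$. For a map $f$ of a closed oriented surface into $X$, write $e[f]$ for the value of $e$ on its homology class. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be a closed connected $4$-manifold with smooth $2$-forms $\nu$ and $\eta$ satisfying \eqref{eq:hyp}. Suppose that $X$ is not an $S^2$-bundle over a surface. Then:
\begin{enumerate}
\item[(i)] $X$ is aspherical;
\item[(ii)] $\pi_1(L)\to\pi_1(X)$ is injective for every leaf $L$ of $\F$;
\item[(iii)] $|e[f]|\le 2g-2$ for every continuous map $f$ into $X$ of a closed connected oriented surface of genus $g\ge1$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:kotschick}
Let $\omega_+$ and $\omega_-$ be symplectic forms on a closed connected $4$-manifold $X$ which induce opposite orientations. If $(\omega_+-\omega_-)^2=0$, then $X$ is ruled or aspherical.
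\end{corollary}

\begin{corollary}\label{cor:novikov}
Let $X$ be a closed connected oriented $4$-manifold which is neither ruled nor aspherical. Every two-dimensional foliation of $X$ with an invariant transverse area form carries a nonzero null-homologous foliation cycle. It also has a leaf which is not conformally hyperbolic.
\end{corollary}

\begin{remark}
We do not prove Kotschick's conjecture in full. We do not know whether every manifold which is symplectic for both orientations admits forms satisfying \eqref{eq:hyp}. Corollary \ref{cor:kotschick} reduces the conjecture to solving one scalar equation on the two symplectic forms. No assumption is made on $\pi_1(X)$. For example, the only simply connected manifolds satisfying \eqref{eq:hyp} are the two $S^2$-bundles over $S^2$.
\end{remark}

\begin{remark}
For taut foliations of $3$-manifolds, (i) and (ii) are Novikov's theorem \cite{no}, and (iii) is Thurston's inequality \cite{t2}, in the singular form associated with Gabai \cite{ga}. The null-homologous cycle in Corollary \ref{cor:novikov} plays the part of the boundary of a Reeb component. Tautness cannot be omitted, as the fibration of $S^3\times S^1$ by tori over $S^2$ shows. Analogues of Novikov's theorem for symplectic foliations of codimension one in higher dimensions are studied in \cite{ve,gnt}; the direct analogue fails in dimension five \cite{ve}.
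\end{remark}

\begin{remark}
Scorpan \cite{sc}, following Kronheimer, proposed that taut foliations of $4$-manifolds should give genus bounds. (His notion of tautness is weaker than ours.) Part (iii) is such a bound. It shows that a compact leaf has least genus among all connected singular surfaces in its homology class. For surface bundles, the boundedness of $e$ is due to Morita \cite{mo}.
\end{remark}

\begin{remark}
The proof counts the zeros of the leafwise antiholomorphic derivative of a map which is critical for a suitable energy. Counting such zeros is the method of Eells and Wood \cite{ew} for harmonic maps between surfaces. Webster \cite{we} and Chen and Tian \cite{ct} used it for complex points of minimal surfaces. Minimal surfaces were applied to foliations of $3$-manifolds by Hass \cite{ha}. The new ingredients here are the energy \eqref{eq:energy} and Lemma \ref{lem:key}, which gives all the zeros the same sign.
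\end{remark}

The paper is arranged as follows. Section 2 introduces the energy and derives restrictions on its critical maps. Section 3 constructs critical maps. Section 4 combines the two to prove Theorem \ref{thm:main} and its corollaries.

\section{Restrictions on Critical Maps}

In this section and the next, $X$ is a closed connected $4$-manifold with forms $\nu,\eta$ satisfying \eqref{eq:hyp}. Let $V=\ker\nu=T\F$, and let $H$ be the $\eta$-orthogonal complement of $V$. Then $TX=V\oplus H$, and $\nu$ is an area form on $H$. On $H$ we have $\eta=c\,\nu$ for a smooth function $c$. After multiplying $\nu$ by a large constant, we may assume that $|c|\le\frac12$.

Choose a Riemannian metric for which $V\perp H$ and the area forms of $V$ and $H$ are $\eta|_V$ and $\nu|_H$. Let $j$ be the positive quarter turn on $V$ and on $H$. Let $J_\pm$ be $j$ on $V$ and $\pm j$ on $H$, and put $\omega_\pm=\eta\pm\nu$. Then $\omega_\pm$ is symplectic and compatible with $J_\pm$, and the two forms induce opposite orientations. Fix a metric connection $\nabla$ on $TX$ which preserves $V$ and $H$, and let $T$ be its torsion. It preserves $J_\pm$ as well.

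For a map $u$ from a connected Riemann surface $\Sigma$ to $X$, define
\begin{equation}\label{eq:energy}
E(u)=\int_\Sigma\mu_u,\qquad \mu_u=\tfrac12|du|^2\,dA+u^*(c\,\nu).
\end{equation}
The measure $\mu_u$ depends only on the conformal structure of $\Sigma$, and
\begin{equation}\label{eq:coercive}
\tfrac14|du|^2\,dA\le\mu_u\le\tfrac34|du|^2\,dA.
\end{equation}
We call $u$ \emph{critical} if $E$ is stationary under variations compactly supported in the interior of $\Sigma$. We call $u$ \emph{conformal} if $|u_x|=|u_y|$ and $\langle u_x,u_y\rangle=0$ in every holomorphic coordinate $z=x+iy$. Replacing $\nu$ by $-\nu$ exchanges $(\omega_+,J_+)$ with $(\omega_-,J_-)$, and changes neither $E$ nor $e$.

In a holomorphic coordinate, write $u_x=a+p$ and $u_y=b+q$, with $a,b\in V$ and $p,q\in H$. Put
\[
\psi=a+jb,\qquad \sigma=p+jq,\qquad \tau=p-jq .
\]
Then $u_x+J_+u_y=\psi+\sigma$ and $u_x+J_-u_y=\psi+\tau$. The expressions $\psi\,d\bar z$ and $\tau\,dz$ are global sections of the complex line bundles $\Lambda^{0,1}\Sigma\otimes u^*V$ and $\Lambda^{1,0}\Sigma\otimes u^*H$.

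\begin{lemma}\label{lem:identities}
In a holomorphic coordinate,
\begin{align}
\mu_u&=\tfrac12\bigl(|\psi|^2+|p|^2+|q|^2\bigr)\,dx\wedge dy+u^*\eta \label{eq:id1}\\
&=\tfrac12|u_x+J_\pm u_y|^2\,dx\wedge dy+u^*\omega_\pm . \label{eq:id2}
\end{align}
In particular, $J_\pm$-holomorphic maps are critical and conformal.
\end{lemma}

\begin{proof}
We have $|\psi|^2=|a|^2+|b|^2-2\eta(a,b)$ and $\eta(u_x,u_y)=\eta(a,b)+c\,\nu(p,q)$. This gives \eqref{eq:id1}. Adding $|p\pm jq|^2=|p|^2+|q|^2\mp2\nu(p,q)$ gives \eqref{eq:id2}. The last assertion holds because $\omega_\pm$ is closed and $J_\pm$ is orthogonal.
\end{proof}

We recall the similarity principle. Let $f$ be a $C^1$ complex function on the open unit disc $D$ with $|\bar\partial f|\le C|f|$. Then $f=\exp(s)h$, where $h$ is holomorphic and $s$ is continuous on $\bar D$. (Take for $s$ the Cauchy transform of the bounded function $\bar\partial f/f$, defined to be $0$ where $f=0$.) So $f$ either vanishes identically or has isolated zeros of positive index. If instead $|\partial f|\le C|f|$, the indices are negative.

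\begin{lemma}\label{lem:key}
There is a constant $C$ such that every smooth conformal critical map $u$ satisfies, in each holomorphic coordinate,
\begin{equation}\label{eq:psi}
|\nabla_x\psi-j\nabla_y\psi|\le C\,|du|\,|\psi| .
\end{equation}
If $\psi\equiv0$, then $u$ is $J_+$-holomorphic or $J_-$-holomorphic, and
\begin{equation}\label{eq:tau}
|\nabla_x\tau+j\nabla_y\tau|\le C\,|du|\,|\tau| .
\end{equation}
\end{lemma}

\begin{proof}
We first record what conformality says. For $v,w\in\C$ put
\[
\Phi(v,w)=|v|^2-|w|^2-2i\langle v,w\rangle=(v-iw)\overline{(v+iw)} .
\]
Identify $V$ and $H$ with $\C$ at a point, preserving metrics and orientations. Conformality means that $\Phi(a,b)+\Phi(p,q)=0$. Taking absolute values, we get
\begin{equation}\label{eq:hopf}
|p^2+q^2|=|\sigma|\,|\tau|=|\psi|\,|a-jb| .
\end{equation}

Let $u_t$ be a variation supported in a small coordinate disc, with variation field $\xi$. For $J=J_\pm$ and $\Psi=u_x+Ju_y$, we have
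\begin{equation}\label{eq:var}
\nabla_t\Psi=\nabla_x\xi+J\nabla_y\xi+T(\xi,u_x)+JT(\xi,u_y).
\end{equation}
The integrals of $u_t^*\eta$ and $u_t^*\omega_\pm$ over the disc do not depend on $t$.

To prove \eqref{eq:psi}, take $\xi$ tangent to $V$. By Darboux's theorem, $X$ is covered by finitely many charts $(s^1,s^2,w^1,w^2)$ in which $\nu=ds^1\wedge ds^2$. We may assume that the disc is mapped into one of them, and that $u_t$ changes only the coordinates $w$. Since the coordinates $s$ are constant along $V$,
\[
|p|^2+|q|^2=\sum_{k,l}h_{kl}(s,w)\bigl(s^k_xs^l_x+s^k_ys^l_y\bigr),
\]
where $h$ is the metric on $H\cong TX/V$. The area form of $h$ is $\nu$, so $\det h\equiv1$. Hence the derivative $\dot h$ of $h$ in the direction $\xi$ is trace free with respect to $h$. A trace free quadratic form on $\C$ has the form $v\mapsto\operatorname{Re}(\kappa v^2)$, and here $|\kappa|\le C|\xi|$. By \eqref{eq:hopf},
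\[
\Bigl|\frac{d}{dt}\bigl(|p|^2+|q|^2\bigr)\Bigr|=\bigl|\operatorname{Re}\bigl(\kappa(p^2+q^2)\bigr)\bigr|\le C\,|du|\,|\psi|\,|\xi| .
\]
The $V$-component of \eqref{eq:var} shows that $\nabla_t\psi$ differs from $\nabla_x\xi+j\nabla_y\xi$ by a term of size at most $C|du||\xi|$. Now differentiate the integral of \eqref{eq:id1} and integrate by parts. Since $u$ is critical,
\[
\Bigl|\int\langle\nabla_x\psi-j\nabla_y\psi,\xi\rangle\,dx\,dy\Bigr|\le C\int|du|\,|\psi|\,|\xi|\,dx\,dy .
\]
As $\xi$ is arbitrary, \eqref{eq:psi} follows.

Next allow $\xi$ to be any variation field, and use \eqref{eq:id2} and \eqref{eq:var} in the same way. We obtain $|\nabla_x\Psi-J\nabla_y\Psi|\le C|du||\Psi|$ for both $J=J_+$ and $J=J_-$. Suppose that $\psi\equiv0$. For $J_-$ this inequality is \eqref{eq:tau}, and for $J_+$ it is
\[
|\nabla_x\sigma-j\nabla_y\sigma|\le C|du||\sigma| .
\]
By the similarity principle in local unitary frames, each of $\sigma$ and $\tau$ vanishes identically or has isolated zeros. By \eqref{eq:hopf}, one of them vanishes at each point. So $\sigma\equiv0$ or $\tau\equiv0$, and $u$ is $J_+$-holomorphic or $J_-$-holomorphic accordingly.
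\end{proof}

\begin{remark}
The Dirichlet energy alone would not do. Its variation along the leaves contains the term $dc(\xi)\,u^*\nu$, which measures the nonintegrability of $H$ and need not vanish where $\psi$ does. The second summand of \eqref{eq:energy} cancels this term. The price is that $E$ changes when the orientation of $\Sigma$ is reversed.
\end{remark}

To deal with holomorphic maps we need two known theorems.

\begin{thmA}
Let $(Y,\omega)$ be a closed connected symplectic $4$-manifold with a compatible almost complex structure $J$. Let $v$ be a simple $J$-holomorphic map of a closed connected Riemann surface into $Y$, with $c_1[v]\ge1$. If the domain is a sphere, assume that $c_1[v]\ge2$. Then $Y$ is $\C P^2$, or is obtained from an $S^2$-bundle over a surface by $k\ge0$ blow-ups.
\end{thmA}

Indeed, $v$ can be perturbed to a symplectic immersion with positive double points \cite{m1}. Smoothing these gives a connected embedded symplectic surface with $c_1>0$ which is not an exceptional sphere. For such a surface the conclusion is stated in \cite[\S1]{ms}; it rests on \cite{m2,liu,oo}.

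\begin{thmB}
A closed symplectic $4$-manifold with $b_2^+>1$ contains no embedded sphere of square zero whose homology class has infinite order.
\end{thmB}

This combines \cite{ta} with \cite[Lemma 5.1]{fs}, exactly as in \cite{mc}.

\begin{lemma}\label{lem:closed}
Let $u$ be a nonconstant smooth conformal critical map of a closed connected Riemann surface $\Sigma$ into $X$. If $e[u]\ge0$ and $e[u]+\chi(\Sigma)>0$, then $X$ is an $S^2$-bundle over a surface.
\end{lemma}

\begin{proof}
The bundle $\Lambda^{0,1}\Sigma\otimes u^*V$ has degree $\chi(\Sigma)+e[u]>0$. If its section $\psi\,d\bar z$ were not identically zero, then by \eqref{eq:psi} its zeros would be isolated and of negative index. So $\psi\equiv0$. By Lemma \ref{lem:key}, after replacing $\nu$ by $-\nu$ if necessary, $u$ is $J_+$-holomorphic. Let $c_1=e+e(H)$ be the first Chern class of $J_+$. We claim that Theorem A applies to $(X,\omega_+)$.

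Suppose first that $\tau\equiv0$. Then $u$ is a nonconstant holomorphic map into a leaf $L$. So $L$ is compact and $e[u]=d\,\chi(L)$ for some $d\ge1$. If $\Sigma$ is a sphere, so is $L$. Otherwise $e[u]>0$, and again $L$ is a sphere. The normal bundle of a leaf is flat, so that of $L$ is trivial and $c_1[L]=2$.

Suppose next that $\tau\not\equiv0$. By \eqref{eq:tau}, the section $\tau\,dz$ has isolated zeros of positive index. Hence $e(H)[u]-\chi(\Sigma)\ge0$, and
\begin{equation}\label{eq:c1}
c_1[u]\ge e[u]+\chi(\Sigma)>0 .
\end{equation}
Let $v$ be the simple curve covered by $u$. Then $c_1[v]\ge1$ and $e[v]\ge0$. The first inequality in \eqref{eq:c1} holds for $v$ also, so $c_1[v]\ge2$ if the domain of $v$ is a sphere. This proves the claim.

Since $\omega_-$ induces the opposite orientation, $X$ is not $\C P^2$. So $X$ is an $S^2$-bundle blown up $k$ times. With the orientation of $\omega_-$ it has $b_2^+=k+1$, and it contains a fiber of the bundle. Theorem B gives $k=0$.
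\end{proof}

Now suppose that the universal cover $\tx$ is contractible, and lift all the structures above to it. Fix unitary trivializations of $V$ and $H$ over $\tx$. For an oriented smooth Jordan curve $\Gamma$ in a leaf of $\tx$, let $\rho(\Gamma)$ be the winding number of its tangent vector in the trivialization of $V$. Reversing $\Gamma$ changes the sign of $\rho(\Gamma)$.

\begin{lemma}\label{lem:disc}
Suppose that $\tx$ is contractible. Let $\Gamma$ be an oriented smooth Jordan curve in a leaf $\tl$ of $\tx$, with $\rho(\Gamma)\ge0$. Let $u\in C^1(\bar D,\tx)$ be smooth, conformal and critical in $D$, and map $\partial D$ to $\Gamma$ with degree one. Then $\Gamma$ is null-homotopic in $\tl$.
\end{lemma}

\begin{proof}
We use the following standard fact.

$(*)$ \emph{Let $f\in C^0(\bar D)\cap C^1(D)$ satisfy $|\bar\partial f|\le C|f|$. Suppose that $f(z)\in\R\,\ell(z)$ on $\partial D$, where $\ell$ is a loop in $\C\setminus\{0\}$ of winding number $-k<0$. Then $f\equiv0$.}

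To see this, write $f=\exp(s)h$ by the similarity principle. The loop $z^k\exp(-s)\ell$ has winding number zero. So there is a polynomial $P$ such that the argument of $\exp(P)z^k\exp(-s)\ell$ lies in $(-\pi/4,\pi/4)$ on $\partial D$. The holomorphic function $(\exp(P)z^kh)^2$ has nonnegative real part on $\partial D$ and vanishes at $0$. It therefore vanishes identically, which proves $(*)$.

Using the trivializations, regard $\psi$ and $\tau$ as complex functions on $\bar D$. In polar coordinates, at points of $\partial D$,
\[
\psi=\exp(i\theta)\bigl(u_r^V+iu_\theta^V\bigr),
\]
where the superscript denotes the component in $V$. The vector $u_\theta$ is tangent to $\Gamma$. If $u_\theta\ne0$, conformality makes $u_r^V$ orthogonal to $\Gamma$; if $u_\theta=0$, it gives $u_r=0$. So $\psi$ is a real multiple of $i\exp(i\theta)$ times the unit tangent vector of $\Gamma$. This loop has winding number $1+\rho(\Gamma)>0$. Since $du$ is bounded, \eqref{eq:psi} allows us to apply $(*)$ to $\bar\psi$. Hence $\psi\equiv0$.

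By Lemma \ref{lem:key}, we may assume that $u$ is $J_+$-holomorphic. On $\partial D$ the vector $u_\theta$ lies in $V$, and hence so does $u_r$. So $\tau=0$ on $\partial D$. By \eqref{eq:tau} and $(*)$, $\tau\equiv0$. Thus $du$ takes values in $V$, and $u$ is a null-homotopy of $\Gamma$ in $\tl$.
\end{proof}

\section{Existence of Critical Maps}

This section uses only the conformal invariance of $E$ and the bounds \eqref{eq:coercive}. The arguments adapt classical ones for the Dirichlet energy, due to Sacks and Uhlenbeck \cite{su}, Schoen and Yau \cite{sy} and Struwe \cite{st}. See \cite{br,gz} for related results on energies with a $2$-form term. We give the proofs because we need to control the sign of $e[u]$.

Embed $X$ isometrically in $\R^n$, and let $\Pi$ be the nearest point projection from a tubular neighborhood of $X$. Criticality makes sense for $W^{1,2}$ maps, using the variations $\Pi(u+t\varphi)$. The Euler--Lagrange equation has the form
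\[
\Delta u=Q(u)(du,du),
\]
with $Q$ smooth. The integrand of $E$ is a positive quadratic form in $du$ with coefficients continuous in $u$. So $E$ is continuous on $W^{1,2}$ and weakly lower semicontinuous. We need two regularity theorems.

\begin{thmC}
A critical map $u\in W^{1,2}(D,X)$ is smooth in $D$. If its trace on $\partial D$ is continuous, then $u$ is continuous on $\bar D$.
\end{thmC}

Interior continuity is proved in \cite{ri} for all energies of the form \eqref{eq:energy}, and smoothness then follows by standard elliptic theory. The boundary statement is proved in \cite{msc}.

\begin{thmD}
Let $u\in C^0(\bar D,\R^N)\cap C^2(D,\R^N)\cap W^{1,2}$ be conformal and satisfy $|\Delta u|\le C|du|^2$. If $u$ maps $\partial D$ monotonically onto a smooth regular Jordan curve, then $u\in C^1(\bar D)$.
\end{thmD}

See \cite{he}, and also \cite[\S2.3]{dht}.

Let $\Sigma$ be closed, with a conformal metric. For $w\in W^{1,2}(\Sigma,X)$, let $A_rw(z)\in\R^n$ be the mean of $w$ over the ball $B_r(z)$. For small $r$, the Poincar\'e inequality gives
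\begin{equation}\label{eq:poincare}
\operatorname{dist}\bigl(A_rw(z),X\bigr)^2\le C\int_{B_r(z)}|dw|^2 .
\end{equation}
So $\Pi A_rw$ is a continuous map for small $r$. Its homotopy class does not depend on $r$, and we call it the class of $w$. This class is locally constant on $W^{1,2}(\Sigma,X)$, and smooth maps are dense \cite[\S4]{scu}. Hence the infimum of $E$ over any set of classes is the same for smooth maps as for $W^{1,2}$ maps.

On the round sphere, \eqref{eq:poincare} holds for all $r\le\pi$, and $A_\pi w$ is constant. So there is $\delta>0$ such that $\Pi A_rw$, $0\le r\le\pi$, is a null-homotopy of every continuous $w\in W^{1,2}(S^2,X)$ with $E(w)<\delta$. It depends continuously on $w$.

\begin{lemma}\label{lem:limits}
Let $\mathcal C$ be a set of homotopy classes of maps of a closed Riemann surface $\Sigma$ into $X$, and let $m$ be the infimum of $E$ on $\mathcal C$. Let $u_k$ be smooth maps in $\mathcal C$ with $E(u_k)\to m$, such that the measures $\mu_{u_k}$ converge weakly to $\mu$.
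\begin{enumerate}
\item[(a)] If $\mu$ has no atoms, then some smooth critical map in $\mathcal C$ has energy $m$.
\item[(b)] Suppose that $\mu$ has an atom of mass $m_0>0$, and let $\epsilon>0$. For large $k$, the map $u_k$ is homotopic to a connected sum of Lipschitz maps $u_k'\colon\Sigma\to X$ and $v_k\colon S^2\to X$ with
\[
E(u_k')<m-m_0+\epsilon,\qquad E(v_k)<m_0+\epsilon .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Pass to a subsequence converging to a map $u$, weakly in $W^{1,2}$ and strongly in $L^2$. Then $E(u)\le m$. Since $\mu$ has no atoms, we can fix $r>0$ so that the energy on every ball of radius $r$ is as small as we like, for $u$ and for all $u_k$ with $k$ large. By \eqref{eq:poincare}, $\Pi A_ru_k$ and $\Pi A_ru$ then represent the classes of $u_k$ and $u$. Also $A_ru_k\to A_ru$ uniformly. So the class of $u$ lies in $\mathcal C$, and $u$ minimizes $E$ in it. Hence $u$ is critical, and it is smooth by Theorem C.

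(b) Take a holomorphic coordinate centered at the atom, and let $\epsilon'>0$ be small. Choose $R$ with $\mu(\{|z|\le R\})<m_0+\epsilon'$. Choose $R'<R$ with $\log(R/R')$ so large that, for each $k$, there is $r_k\in(R',R)$ with
\[
\int_0^{2\pi}|\partial_\theta u_k(r_k,\theta)|^2\,d\theta<\epsilon' .
\]
This is possible because the energies are bounded. The loop $u_k(r_k,\cdot)$ lies in a small ball. Coning it off there gives a Lipschitz disc of energy at most $C\epsilon'$, for either orientation of the disc. Use this disc to cap off the restrictions of $u_k$ to the outside and to the inside of the circle $|z|=r_k$. The resulting maps $u_k'$ and $v_k$ have the required properties if $\epsilon'$ is small and $k$ is large.
\end{proof}

Every smooth critical map $S^2\to X$ is conformal. Indeed, the second summand of \eqref{eq:energy} is invariant under orientation preserving reparametrizations. So the Hopf differential of a critical map is holomorphic, as for harmonic maps, and on $S^2$ it must vanish.

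\begin{lemma}\label{lem:sphere}
If $e$ does not vanish on $\pi_2(X)$, there is a smooth critical map $u\colon S^2\to X$ with $e[u]>0$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ consist of the classes of maps $S^2\to X$ on which $e$ is positive. It is nonempty, and $m\ge\delta>0$. Take a smooth minimizing sequence $u_k$. By Hersch's lemma \cite{her}, we may precompose with M\"obius transformations so that each $\mu_{u_k}$ has its center of mass at the origin of $\R^3$. Pass to a weak limit $\mu$ of these measures. It has mass $m$ and the same center of mass, so it is not concentrated at one point.

Suppose that $\mu$ has an atom, of mass $m_0$. Then $0<m_0<m$. For small $\epsilon$, both maps in Lemma \ref{lem:limits}(b) have energy less than $m$. So $e[u_k']\le0$ and $e[v_k]\le0$. This contradicts $e[u_k']+e[v_k]=e[u_k]>0$. Hence $\mu$ has no atoms, and Lemma \ref{lem:limits}(a) applies.
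\end{proof}

\begin{lemma}\label{lem:flow}
If every smooth critical map $S^2\to X$ is constant, then $X$ is aspherical.
\end{lemma}

\begin{proof}
Consider the negative gradient flow of $E$ on the round sphere,
\[
\partial_tu=\Delta u-Q(u)(du,du),\qquad \frac{d}{dt}E(u)=-\int_{S^2}|\partial_tu|^2 .
\]
This is a semilinear parabolic system. Smooth initial maps have unique smooth solutions, which depend continuously on the initial map and continue as long as $|du|$ is bounded. A bound on $|du|$ gives interior bounds on all derivatives, by the parabolic $L^p$ and Schauder estimates.

Let $[0,t_*)$ be the maximal interval of existence of a solution. We claim that $|du|$ is bounded on it. If not, choose points $(z_k,t_k)$ with $t_k\to t_*$ and
\[
\lambda_k=|du(z_k,t_k)|=\max_{S^2\times[0,t_k]}|du|\longrightarrow\infty .
\]
Rescale about $(z_k,t_k)$, by $\lambda_k$ in space and $\lambda_k^2$ in time. A subsequence converges smoothly on compact subsets of $\C\times[-1,0]$ to a solution $w$ with $|dw(0,0)|=1$. The space-time integral of $|\partial_tu|^2$ is invariant under the rescaling. Over the time interval $[t_k-\lambda_k^{-2},t_k]$ it tends to zero, because $E$ is monotone and bounded. So $w$ is independent of time, and is a nonconstant critical map $\C\to X$ of finite energy. A point has zero capacity, so $w$ is critical as an element of $W^{1,2}(S^2,X)$. By Theorem C it is smooth on $S^2$, contrary to the hypothesis. This proves the claim.

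It follows that $t_*=\infty$. Along a sequence of times at which $\int|\partial_tu|^2\to0$, the solution subconverges smoothly to a critical map, which is constant. Hence $E(u(t))\to0$.

Now let $F\colon P\times S^2\to X$ be smooth, with $P$ a closed manifold, and apply the flow to each sphere $\{y\}\times S^2$. By Dini's theorem, at some time all the spheres have energy less than $\delta$. The averaging null-homotopy then deforms $F$ to a map which factors through $P$.

Suppose that $X$ is not aspherical. Let $k\ge2$ be least with $\pi_k(\tx)\ne0$, and let $P=S^{k-2}$, or a point if $k=2$. By the Hurewicz theorem, there is a smooth map $P\times S^2\to S^k\to\tx$ which is nonzero in $H_k(\tx)$. Project it to $X$ and lift the deformation just constructed. The map becomes homotopic to one which factors through $P$. This is impossible, since $\dim P<k$.
\end{proof}

\begin{lemma}\label{lem:genus}
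Suppose that $\pi_2(X)=0$. Let $f\colon\Sigma\to X$ be a map of a closed connected oriented surface of genus $g\ge1$ which sends no essential simple closed curve to a null-homotopic loop. Then, for some complex structure on $\Sigma$, there is a nonconstant smooth conformal critical map $u\colon\Sigma\to X$ with $e[u]=e[f]$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ consist of the classes of the compositions of $f$ with orientation preserving diffeomorphisms of $\Sigma$. Let $m$ be the infimum of $E$ over all maps in $\mathcal C$ and all complex structures. Take a minimizing sequence of smooth maps $u_k$ and complex structures $i_k$.

Let $l>0$ be the least length of a noncontractible loop in $X$. On an embedded essential annulus conformal to $S^1\times[0,h]$, the map $u_k$ has energy at least $hl^2/8\pi$. So the moduli of such annuli are bounded. By the collar lemma and Mumford's compactness theorem \cite{mum}, or directly if $g=1$, the $i_k$ lie in a compact part of moduli space. After composing with diffeomorphisms and passing to a subsequence, $i_k$ converges smoothly to a complex structure $i_\infty$. Then $u_k$ is a minimizing sequence for $i_\infty$ as well. We may assume that its energy measures converge.

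The limit has no atom. Otherwise the map $u_k'$ of Lemma \ref{lem:limits}(b) would have energy less than $m$, and it lies in $\mathcal C$ because $\pi_2(X)=0$. So Lemma \ref{lem:limits}(a) gives a smooth critical map $u$ in $\mathcal C$ with energy $m$. The second summand of \eqref{eq:energy} does not involve the complex structure. Hence the Dirichlet energy of $u$ is stationary under all variations of $i_\infty$, which means that $u$ is conformal.
\end{proof}

\begin{lemma}\label{lem:plateau}
For every oriented smooth Jordan curve $\Gamma\subset\tx$, there is a map $u\in C^1(\bar D,\tx)$ which is smooth, conformal and critical in $D$, and maps $\partial D$ to $\Gamma$ with degree one.
\end{lemma}

\begin{proof}
Embed $\tx$ isometrically as a closed submanifold of some $\R^N$ \cite{mu}. Consider the maps in $W^{1,2}(D,\tx)$ whose trace is a continuous, weakly monotone, degree one parametrization of $\Gamma$. Such maps exist because $\tx$ is simply connected. We minimize $E$ among them as in the classical Plateau problem \cite[Chapter 4]{dhs}. By conformal invariance, a minimizing sequence can be normalized at three boundary points. By \eqref{eq:coercive} and the Courant--Lebesgue lemma, its traces are then equicontinuous. A weak limit $w$ is therefore admissible, and is a minimizer. The second summand of \eqref{eq:energy} is invariant under orientation preserving diffeomorphisms of $\bar D$. So the Dirichlet energy of $w$ is stationary under these diffeomorphisms, and $w$ is conformal.

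Let $\bar w$ be the projection of $w$ to $X$. Variations of $\bar w$ lift to $\tx$, so $\bar w$ is critical. By Theorem C, it is smooth in $D$ and continuous on $\bar D$. Let $u$ be the continuous lift of $\bar w$ with the same boundary values as $w$. It is conformal and critical. Its image is compact, so $|\Delta u|\le C|du|^2$ in $\R^N$. By Theorem D, $u\in C^1(\bar D)$.
\end{proof}

\section{The Main Result}

We now combine the restrictions of Section 2 with the critical maps of Section 3.

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) Suppose that $e$ does not vanish on $\pi_2(X)$. Lemma \ref{lem:sphere} gives a critical sphere $u$ with $e[u]>0$. It is nonconstant and conformal, so $X$ is an $S^2$-bundle by Lemma \ref{lem:closed}. This is excluded.

Thus every critical sphere $u$ has $e[u]=0$, and so $e[u]+\chi(S^2)=2>0$. By Lemma \ref{lem:closed} again, every critical sphere is constant. By Lemma \ref{lem:flow}, $X$ is aspherical.

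(ii) It is enough to show that every leaf $\tl$ of $\tx$ is simply connected. If not, $\tl$ contains a smooth Jordan curve $\Gamma$ which is essential in $\tl$. By (i), $\tx$ is contractible, so $\rho(\Gamma)$ is defined. Orient $\Gamma$ so that $\rho(\Gamma)\ge0$. Lemma \ref{lem:plateau} provides a disc to which Lemma \ref{lem:disc} applies. So $\Gamma$ is null-homotopic in $\tl$, a contradiction.

(iii) Suppose that the inequality fails, and choose a counterexample $f\colon\Sigma\to X$ of least genus $g\ge1$. Orient $\Sigma$ so that $e[f]>2g-2$.

Suppose that $f$ sends an essential simple closed curve to a null-homotopic loop, and compress along that curve. If the curve is nonseparating, we obtain a map of a surface of genus $g-1$ with the same value of $e$. For $g>1$ this contradicts the choice of $g$, and for $g=1$ it contradicts $\pi_2(X)=0$. If the curve separates, we obtain maps of surfaces of genera $g_1,g_2\ge1$ with $g_1+g_2=g$. By the choice of $g$,
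\[
e[f]\le(2g_1-2)+(2g_2-2)<2g-2,
\]
which is again a contradiction.

So Lemma \ref{lem:genus} applies. It gives a nonconstant conformal critical map $u$ with $e[u]>2g-2=-\chi(\Sigma)\ge0$. By Lemma \ref{lem:closed}, $X$ is an $S^2$-bundle. This final contradiction proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kotschick}]
Put $\nu=\omega_+-\omega_-$ and $\eta=\omega_+$. Since $\nu\wedge\nu=0$, we have $2\nu\wedge\eta=\omega_+^2-\omega_-^2$. This is nowhere zero, because the two forms induce opposite orientations. So \eqref{eq:hyp} holds, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:novikov}]
The transverse area form is a closed, nowhere zero $2$-form $\nu$ with $\nu\wedge\nu=0$. Together with the orientation of $X$, it orients the leaves. By Theorem \ref{thm:main}, no closed $2$-form is positive on the leaves. By Sullivan's theorem \cite{sul}, an oriented foliation of a closed manifold admits such a form unless some nonzero foliation cycle is null-homologous. So such a cycle exists, and $e$ vanishes on it. If all leaves were conformally hyperbolic, then by Candel's theorem \cite{ca} $e$ would be negative on every nonzero foliation cycle. Hence some leaf is not hyperbolic.
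\end{proof}

\end{document}
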